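# Maximum flow on surfaces in strongly polynomial near-linear time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that computes a maximum flow and a minimum cut in a directed graph of size $n$ and genus $g$, with real capacities, in $(g+1)^{O(1)}n\log^{O(1)}n$ arithmetic operations. The previous bound was $g^{O(g)}n^{3/2}$. This answers a question of Chambers, Erickson, Fox and Nayyeri that was open even for undirected minimum cuts. For polynomially bounded integer capacities the running time is $(g+1)^{O(1)}n(\log\log n)^2$, which improves the $O(n\log n)$ bound even for planar digraphs.

## 1. Introduction

Let $G$ be a directed network with source $s$ and sink $t$, and with $n$ vertices and edges in total. It is given with a cellular embedding in an orientable surface of genus $g$.

### Previous results

**Real capacities.** Planar networks take $O(n\log n)$ time, by Borradaile and Klein [BK09]. Erickson [Eri10] showed that the underlying parametric method can need $\Omega(n^2)$ pivots on the torus.

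For positive genus the best bound is $g^{O(g)}n^{3/2}$, by Chambers, Erickson and Nayyeri [CEN12]. Their conference version announced $(g\log n)^{O(g)}n$, but the journal version and the later account [CEFN] state only the $n^{3/2}$ bound. Strongly polynomial algorithms for general graphs remain essentially quadratic on sparse inputs [Orl13, KP26].

For undirected minimum cuts, Chambers, Erickson, Fox and Nayyeri [CEFN] obtain $g^{O(g)}n\log\log n$ and $2^{O(g)}n\log n$. They write that they are "divided on whether to conjecture" that $O(g^c n\operatorname{polylog}n)$ is possible, or that the problem is "fixed-parameter quadratic" in the genus.

**Integer capacities at most $C$.** Here [CEN12] gives $O(g^8n\log^2n\log^2(nC))$, and general graphs take almost-linear time for polynomially bounded $C$ [CKL+22]. For planar digraphs the best bound is still $O(n\log n)$. Faster planar algorithms are known for undirected graphs [INSW11] and for unit capacities [EK13].

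### New results

All algorithms are deterministic, and all exponents are absolute constants.

**Theorem 1.** For nonnegative real capacities, a maximum $s,t$-flow and a minimum $s,t$-cut can be computed with $(g+1)^{O(1)}n\log^{O(1)}n$ arithmetic operations and comparisons. The algorithm is strongly polynomial.

**Theorem 2.** There is a constant $\varepsilon_0>0$ such that, for integer capacities at most $C\le 2^{n^{\varepsilon_0}}$, both can be computed in $(g+1)^{O(1)}n(\log\log(nC))^2$ time on a RAM with $\Theta(\log(nC))$-bit words.

Theorem 1 decides the question of [CEFN] in favor of polynomial dependence on the genus. We have not optimized the exponents, and they are large. We do not obtain $O(n\log n)$ for real capacities and fixed positive genus.

### Method and credit

The starting point is an idea of Karczmarz [Kar24]: run a scaling algorithm for negative cycles on a dense distance graph through a closest-pair data structure. A test then costs much less than reading the original graph, so one can afford many tests.

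- Section 3 lowers the cost of a test on a dense distance graph of size $N$ from his $\tilde O(N^{3/2})$ to $\tilde O(N)$. It adapts the algorithm of Li [Li25], which builds on [BNW22].
- Section 4 is the main new step. It shows that $\tilde O(N)$ approximate tests solve a parametric problem with real costs *exactly*. Since $N\approx\sqrt n$, this is near-linear in $n$. The proximity arguments are in the spirit of Tardos [Tar86].
- Section 5 reduces surface flows to that problem, starting from the homology linear program of [CEN12]. Long tubes are the obstacle. We handle them using a second observation of [Kar24], that shortest paths between two holes all wind nearly equally often, together with Clarkson's reweighting [Cla95].

The polylogarithmic-size pieces used for Theorem 2 follow [INSW11].

## 2. Conventions and quoted results

We write $\|\cdot\|$ for the maximum norm. A potential $p$ is *$\eta$-feasible* for weights $w$ if $w(uv)+p(u)-p(v)\ge-\eta$ on every edge. It is *feasible* if this holds with $\eta=0$. Each edge of an embedded graph consists of two opposite *darts*, each with its own cost. A matrix is *Monge* if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ for all $i<i'$ and $j<j'$. Adding row and column offsets preserves this property.

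**(F1) Closest pairs** [Epp95]. Let $\varphi(p,q)$ be any real function. Suppose that sets of at most $N$ elements of either kind support insertion, deletion, and finding the best partner of a query element, each in $\operatorname{polylog}N$ time. Then the pair minimizing $\varphi$ between two dynamic sets can be maintained in $\operatorname{polylog}N$ amortized time per update.

**(F2) Ellipsoid method** [GLS88, Theorem 3.2.1]. Given $R\ge1>r>0$, one can adaptively choose $\operatorname{poly}(d,\log(R/r))$ queries $x\in\mathbb Q^d$, each answered by a nonzero integer vector $a$, with the following guarantee. No cube of radius $r$ inside $[-R,R]^d$ satisfies all the resulting inequalities $a\cdot y\le a\cdot x$. The running time and the bit lengths are polynomial in $d$, $\log(R/r)$ and the bit length of the answers.

**(F3) Hoffman's bound** [Sch86, Theorem 10.5]. Let $Ay\le\beta$ be a feasible system in $d$ variables, where $A$ is integral with entries of magnitude at most $V$. A point violating each inequality by at most $\theta$ is within distance $d\cdot d!\,V^d\theta$ of a solution.

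**(F4) Plane graphs with $m$ edges.**

- (a) [KMS13] For any $r\ge2$, a simple plane graph can be divided in linear time into $O(1+m/r)$ regions of $O(r)$ edges. Each region shares $O(\sqrt r)$ vertices with the others, and these lie on $O(1)$ of its faces. (Triangulate first, and delete the added edges afterwards.)
- (b) [FR06, Kle05, MW10]; see [Kar24, Section 5]. Suppose the graph is connected, has nonnegative costs, and has $\tau$ marked vertices on $O(1)$ faces. In $O((m+\tau^2)\log m)$ time one can compute Monge matrices indexed by marked vertices, with $O(\tau\log(2\tau))$ rows and columns in total. Their entrywise minimum is the distance matrix of the marked vertices.
- (c) Single-source distances take $O(m)$ time for nonnegative costs [HKRS97]. For real costs, a feasible potential or a negative cycle can be found in $O(m\log^2m)$ time [KMW10].

**(F5) Parametric planar distances** [BK09, Eri10]. Consider a connected plane graph with $m$ edges and nonnegative dart costs $c$. Let $\omega$ be the signed indicator of a dual path between two faces, and let $p$ be a vertex on one of those faces. The values $\lambda$ for which $c-\lambda\omega$ has no negative cycle form an interval $[\lambda^-,\lambda^+]$ containing $0$. Its endpoints are integers if $c$ is integral. In $O(m\log m)$ time one can compute this interval and $O(m)$ *breakpoints*, such that all distances from $p$ are affine in $\lambda$ between consecutive breakpoints.

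In (F5), negative $\lambda$ is handled by mirroring the embedding. Erickson assumes generic costs; the leafmost pivot rule of [BK09] removes that assumption (see [EFL18, Section 1]).

## 3. Negative cycles in block graphs

A *block graph* is a digraph whose edges are partitioned into blocks. A block has a list of vertices $u_1,u_2,\dots$ (its rows), a list $v_1,v_2,\dots$ (its columns), and one edge $u_iv_j$ for every pair $(i,j)$. The weights in each block form a Monge matrix, to which we have random access. A single edge is a $1\times1$ block.

The *size* $N$ is the total number of rows and columns. We ignore isolated vertices, so there are at most $N$ vertices. A block graph is *regular* if it has no loops and each vertex occurs $O(1)$ times as a row or column.

**Lemma 3.1.** In a regular block graph, let $S$ and $T$ be sets of vertices carrying real offsets. Under insertions and deletions, one can maintain an edge from $S$ to $T$ minimizing its weight plus the two offsets, in $\operatorname{polylog}N$ amortized time per update.

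*Proof.* Keep one structure per block and a heap of their answers. By (F1) and symmetry, it suffices to maintain a set of rows and find the best row for a query column.

Store the rows in a binary trie on their indices. At a node with two nonempty children, consider the columns for which the left child's best row is at least as good as the right child's. By the Monge property they form a prefix, and we store its length. A query descends the trie in $O(\log N)$ time. An update recomputes $O(\log N)$ prefix lengths from the bottom up by binary search, in $O(\log^3N)$ time. ∎

Let $K[X]$ be an induced subgraph of a regular block graph $K$. In $|X|\operatorname{polylog}N$ time we can now find its lightest edge or relax all its edges once. Given a feasible potential, we can run Dijkstra's algorithm from arbitrary initial labels within the same bound.

We can also run Dijkstra's algorithm with the *clipped* weights $\max(w,0)$, although these need not be Monge. Let $S$ hold the settled vertices, offset by their distances, and let $T$ hold the rest. Suppose the best edge has value $\theta$ and the last settled distance is $\theta_0$. The head of that edge is settled next, at distance $\max(\theta,\theta_0)$. Indeed, if $\theta\le\theta_0$, the edge attains the least possible distance $\theta_0$. If $\theta>\theta_0$, all edges from $S$ to $T$ are positive and clipping has no effect.

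Once $T$ is loaded, such a search costs $\operatorname{polylog}N$ per settled vertex. It can be undone at the same cost.

**Theorem 3.2.** Let $K$ be a regular block graph with real weights at least $-W$, and let $0<\eta\le W$. In $N\operatorname{polylog}(N)\log(2W/\eta)$ time one can find a simple negative cycle or an $\eta$-feasible potential.

*Proof.* We follow [Li25], counting vertices instead of edges. By repeated reweighting and rescaling, it suffices to treat $W=1$ and $\eta=1/2$. Put $\bar w=w+1/2$ and $\operatorname{len}=\max(\bar w,0)$. On every edge,
$$w\le\operatorname{len}\qquad\text{and}\qquad w\le2\bar w-\operatorname{len}.$$
Balls and distances below refer to $\operatorname{len}$.

The procedure $\mathrm{Solve}(X,D)$ returns a feasible potential for $\bar w$ on $K[X]$, or stops the whole algorithm with a negative cycle for $w$. It requires that either $D=N$, or all distances in $K$ between vertices of $X$ are at most $D$. The first call is $\mathrm{Solve}(V(K),N)$.

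*Finding a cycle.* Call a walk $Z$ in $K[X]$ a *witness* if $\bar w(Z)<0$ and $\operatorname{len}(Z)>D$. A witness satisfies $w(Z)<-D$. If $D=N$, it contains a negative cycle, since simple paths weigh more than $-N$. Otherwise a shortest return path closes it into a negative closed walk. In both cases we extract a simple negative cycle.

*Base cases.* If $|X|\le1$, return zero. If $D<1/2$, then either the zero potential is feasible, or some edge has $w<-1/2$ and a shortest return path closes it into a negative cycle.

*Merging.* Put $q=10\lceil\log_2N\rceil$ and $\delta=D/(8q^2)$. A *split* of $X$ is a pair $U\subseteq U'\subseteq X$ such that $U'$ contains every vertex at distance at most $\delta$ from $U$ in $K[X]$, or every vertex at distance at most $\delta$ to $U$. Its *parts* are $U'$ and $X\setminus U$.

Every walk of length at most $D$ consists of $O(q^2)$ subwalks, each inside one part, joined by single edges. To see this, stay in $X\setminus U$ until the walk meets $U$, and then stay in $U'$ until the walk leaves it. Each passage from $U$ to the outside of $U'$ uses length more than $\delta$. For the second kind of split, read the walk backwards.

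Suppose both parts have feasible potentials. Start with labels $p=0$ and perform $O(q^2)$ rounds. A round treats each part in turn: it runs Dijkstra's algorithm for $\bar w$ in that part, and then relaxes all edges of $K[X]$ once.

Afterwards $p(v)\le\bar w(Z)$ for every walk $Z$ of length at most $D$ ending at $v$. Moreover, $p(v)$ is the weight of a recorded walk with $O(q^2|X|)$ edges. If $p$ is not feasible, some edge has $p(u)+\bar w(uv)<p(v)\le0$. Appending it to the recorded walk for $u$ gives a witness.

*Splitting.* Let $m=|X|$. To *grow a ball*, find the first $j\ge0$ for which the ball of radius $(j+1)\delta$ has at most $1+1/q$ times as many vertices as the ball of radius $j\delta$. Call these the outer and inner balls. Since $(1+1/q)^{q^2}>N$, the outer radius is at most $D/8$.

Start with $U^+=U^-=\emptyset$. While both sets have fewer than $m/4$ vertices, choose a vertex $v_0\in X$ in neither. Grow an out-ball around $v_0$ in $K[X\setminus U^+]$ and an in-ball in $K[X\setminus U^-]$, settling vertices alternately. If one search finishes having settled at most $m/2$ vertices, stop both and add its inner ball to the corresponding set. Charge the work to that inner ball. There are two outcomes.

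1. The loop ends with a set $U\in\{U^+,U^-\}$ satisfying $m/4\le|U|<3m/4$. Let $U'$ be the union of its outer balls, so that $|U'|\le(1+1/q)|U|$. The pair $(U,U')$ is a split. Indeed, given a path of length at most $\delta$ from $U$ (respectively, to $U$), consider the first inner ball that met it. The whole path was still present then, so its other end lies in the corresponding outer ball. Recurse on both parts with parameter $D$, and merge.

2. For some $v_0$, both searches exceed $m/2$ vertices. Then both balls of radius $D/8$ around $v_0$ in $K[X]$ exceed $m/2$ vertices. In each direction, one of the next $q^2$ shells of width $\delta$ has at most $m/q$ vertices. Let $B^\pm\subseteq\bar B^\pm$ be the balls bounding these two shells. Split $X$ by $(B^+,\bar B^+)$, and split $\bar B^+$ by $(\bar B^+\cap B^-,\bar B^+\cap\bar B^-)$. Recurse with parameter $D$ on $X\setminus B^+$ and $\bar B^+\setminus B^-$, which each have fewer than $m/2$ vertices. Recurse with $D/2$ on $\bar B^+\cap\bar B^-$, which is valid because both radii are at most $D/4$. Then merge twice.

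Each recursive call halves $D$ or has at most $0.9m$ vertices, so the depth is $O(\log N)$. The total size grows by a factor of at most $1+2/q$ per level, so it stays $O(N)$. Each call costs $|X|\operatorname{polylog}N$ apart from its recursive calls. ∎

## 4. Exact optimization over parametric block graphs

In a *parametric block graph*, each edge $e$ has a real cost $c_e$ and a label $h_e\in\mathbb Z^d$ with $\|h_e\|\le L$, where $L\ge1$. In each block the costs are Monge, and the labels have the form $h_{ij}=\alpha_i+\beta_j$. Hence the weights $w_x=c-h\cdot x$ are Monge for every $x\in\mathbb R^d$.

The parameters for which there is no negative cycle form the polyhedron
$$P=\{x: h(Z)\cdot x\le c(Z)\text{ for every simple cycle }Z\}.$$

**Theorem 4.1.** Suppose $P$ is nonempty and bounded. Its lexicographically largest point $x^*$, together with a feasible potential for $w_{x^*}$, can be computed

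- (a) in $N\operatorname{poly}(d,\log(NLC))$ time, if the costs are integers of magnitude at most $C$;
- (b) with $N^2\operatorname{poly}(d,\log(NL))$ operations, for arbitrary real costs.

**Normalization.** Replace each vertex by a bidirected path with one vertex for each of its occurrences. Give each column a fresh vertex, joined by one edge to the vertex for its occurrence. Add a directed path starting at a root $\rho$, with one outgoing edge to each bidirected path. All new edges have zero cost and zero label.

This preserves $P$ and changes $N$ by a constant factor. The graph is now regular, and $\rho$ reaches every vertex. In each block other than a single edge, a column's vertex is entered only by the edges of that column.

A *point* is a pair $z=(x,\pi)$, where $\pi$ is a potential with $\pi(\rho)=0$. Let $z^*=(x^*,\pi^*)$, where $\pi^*$ is the distance from $\rho$ under $w_{x^*}$. The *slack* of an edge $e=uv$ is
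$$\sigma_e(z)=c_e-h_e\cdot x+\pi(u)-\pi(v).$$
All slacks are nonnegative at $z^*$. An edge is *tight* if its slack at $z^*$ is zero.

### 4.1 Approximation at a given scale

**Lemma 4.2.** Let $\Delta>0$, $R\ge1$ and $0<\varepsilon<1$, and suppose all costs are at least $-\Delta$. With $N\operatorname{poly}(d,\log(NLR/\varepsilon))$ operations we can either reject or return a point $\hat z$ with $\|\hat z-z^*\|\le\varepsilon\Delta$. We never reject if $\|x^*\|\le R\Delta$.

*Proof.* Rescale so that $\Delta=1$. Let $Q=P\cap[-R-2,R+2]^d$, and put
$$M=d!(NL)^d,\qquad b=\big((M+1)^{d-1},\dots,M+1,1\big).$$
By Cramer's rule, each edge of the polytope $Q$ has an integer direction vector of norm at most $M$. The product of such a vector with $b$ has the sign of its first nonzero entry. So if $Q\neq\emptyset$, its lexicographic maximum $y^*$ is the unique maximizer of $b$ on $Q$.

Let $\chi$ be the constant in (F3) for entries bounded by $\max(NL,\|b\|)$. Choose $\eta$ so that $\xi=2N\chi\eta$ satisfies $N(2\eta+dL\xi)=\varepsilon$. In particular, $\xi<\varepsilon$.

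Run (F2) in $[-R-3,R+3]^d$ with $r=\eta/(\|b\|_1+dNL)$. Answer a query $x$ as follows.

1. If some $|x_i|>R+2+\eta$, answer with the corresponding signed unit vector.
2. Otherwise apply Theorem 3.2 to $w_x+\eta$, with $W=1+dL(R+3)$. If it returns a cycle $Z$, then $h(Z)\cdot x>c(Z)+\eta$. Answer $h(Z)$, which is nonzero because $P\ne\emptyset$.
3. Otherwise we have a $2\eta$-feasible potential $p$ for $w_x$. Record $(x,p)$ and answer $-b$.

Let $(\hat x,p)$ be the record maximizing $b\cdot\hat x$. Reject if there is no record or if $\|\hat x\|>R+1$.

Suppose $Q\neq\emptyset$. Answers of types 1 and 2 remove no point of the cube of radius $r$ around $y^*$. So some answer of type 3 removes such a point, which gives $b\cdot\hat x\ge b\cdot y^*-\eta$. Also, $\hat x$ violates each constraint of $Q$ by at most $2N\eta$. Applying (F3) to $Q\cap\{y:b\cdot y\ge b\cdot y^*\}=\{y^*\}$ gives
$$\|\hat x-y^*\|\le\xi. \tag{1}$$

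If $\|x^*\|\le R$, then $y^*=x^*$, and by (1) we do not reject. Conversely, suppose we do not reject. By (F3), some point of $P$ is within $\xi$ of $\hat x$, so $Q\neq\emptyset$. By (1), $y^*$ lies in the interior of the box, and convexity gives $y^*=x^*$.

Finally, run the clipped search from $\rho$ on the weights $w_{\hat x}(uv)+p(u)-p(v)$. Set $\hat\pi(v)=\operatorname{dist}(v)+p(v)-p(\rho)$. Replacing $x^*$ by $\hat x$ and then clipping changes the weight of any simple path by at most $N(dL\xi+2\eta)$. Hence $\|\hat\pi-\pi^*\|\le\varepsilon$. Return $(\hat x,\hat\pi)$. ∎

*Proof of Theorem 4.1(a).* By Cramer's rule, $\|x^*\|\le NMC$, and the coordinates of $z^*$ have a common denominator at most $M$. Apply Lemma 4.2 with $\Delta=C$, $R=NM$ and $\varepsilon=1/(3CM^2)$. Recover each coordinate exactly by continued fractions. ∎

### 4.2 Approximation at an unknown scale

A *form* is an affine function
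$$\varphi(z)=\theta-a\cdot x+\pi(u)-\pi(v),\qquad a\in\mathbb Z^d,\quad\|a\|\le2L.$$
Every form is $\Lambda$-Lipschitz, where $\Lambda=2dL+2$. A family of forms is *spanning* if their linear parts vanish simultaneously only at $0$. A *basis* is a minimal spanning family.

The slacks of the tight edges are spanning. Indeed, $x^*$ is a vertex of $P$, so there are $d$ cycles of tight edges with independent labels. Summing the linear parts around these cycles forces $x=0$. A shortest-path tree then forces $\pi=0$.

**Lemma 4.3.** There is an integer $\kappa=(2dLN)^{O(d)}$ such that every basis $B$ and all points $z,z'$ satisfy
$$\|z-z'\|\le\kappa\max_{\varphi\in B}|\varphi(z)-\varphi(z')|.$$
Given a spanning family of $O(N)$ forms, a basis and its common zero can be found with $N\operatorname{poly}(d)$ operations.

*Proof.* The pairs $uv$ of a spanning family form a connected graph. Otherwise we could shift $\pi$ on a component not containing $\rho$. Take a spanning tree and use its forms to eliminate $\pi$. The remaining forms become affine functions of $x$, with integer coefficients of magnitude at most $2LN$ and of rank $d$. Choose $d$ independent ones by Gaussian elimination, and solve.

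For the inequality, apply this construction to $B$, and let $\theta$ be the maximum on the right. Each of the $d$ reduced functions differs by at most $N\theta$ between $z$ and $z'$. Cramer's rule gives $\|x-x'\|\le d!(2LN)^d\theta$. Summing along tree paths gives $\|\pi-\pi'\|\le N\theta+2dLN\|x-x'\|$. ∎

**Lemma 4.4.** Let $(r_{ij})$ be a nonnegative Monge matrix with a zero in every column. Let $f(j)$ be the first row with a zero in column $j$. Then $f$ is nondecreasing. Row $i$ is nonincreasing on the prefix $\{j:f(j)<i\}$ and nondecreasing on the remaining suffix.

*Proof.* Suppose $j<j'$ and $f(j')<f(j)$. The Monge inequality gives $r_{f(j'),j}+r_{f(j),j'}\le0$, contradicting the definition of $f(j)$.

If $f(j)<i$ and $j'<j$, the Monge inequality gives $r_{f(j),j'}+r_{ij}\le r_{ij'}$. If $f(j)>i$ and $j'>j$, it gives the same inequality. If $f(j)=i$, then $r_{ij}=0$. In each case $r_{ij}\le r_{ij'}$. ∎

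**Lemma 4.5.** Given any point $z$ and $0<\varepsilon<1$, we can decide whether $z=z^*$. If not, we can find $\hat z$ with $\|\hat z-z^*\|\le\varepsilon\|z-z^*\|$. This takes $N\operatorname{poly}(d,\log(NL/\varepsilon))$ operations.

*Proof.* Replace each cost $c_e$ by $\sigma_e(z)$. This translates the problem, so we may assume $z=0$. Put $D=\|z^*\|$ and $\nu=\max(0,-\min_e c_e)$. Slacks at $z^*$ are nonnegative, so $\nu\le\Lambda D$.

In each block write $c_{ij}=\mu_j+r_{ij}$, where $\mu_j$ is the minimum of column $j$. The *candidates* are those numbers among $1$, the $|\mu_j|$ and the $r_{ij}$ that are positive and at least $\nu$. By Lemma 4.4 they form $O(N)$ sorted lists. We can describe these lists implicitly using $O(N\log N)$ matrix accesses.

We claim that if $D>0$, some candidate $\Delta_0$ satisfies
$$D/(2\kappa)\le\Delta_0\le2\Lambda D. \tag{2}$$
Apply Lemma 4.3 to a basis of tight slacks. It gives a tight edge $(i,j)$ with $D/\kappa\le|c_{ij}|\le\Lambda D$. Since $-\nu\le\mu_j\le c_{ij}$, the number $\Delta_0=\max(\nu,|\mu_j|,r_{ij})$ satisfies (2).

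To *test* a candidate $\Delta$, call Lemma 4.2 with $R=2\kappa$ and accuracy $\varepsilon/(8\Lambda)$. If the call accepts, discard all candidates that are at least $\Delta$. If it rejects, discard all that are at most $\Delta$. Always test the median of the list medians, weighted by the current list lengths. This discards at least a quarter of the remaining candidates, so $O(\log N)$ tests exhaust them.

Let $\Delta$ be the smallest accepted value and $\hat z$ its output. There are two cases.

- If $D=0$, then $1$ is a candidate, every test accepts, and $\|\hat z\|\le\Delta/(8\Lambda)$.
- If $D>0$, then by (2) every tested value at least $\Delta_0$ is accepted. So $\Delta_0$ is discarded by an acceptance, and $\Delta\le\Delta_0\le2\Lambda D$. It follows that $\|\hat z-z^*\|\le\varepsilon D$ and $\|\hat z\|\ge3\Delta/(8\Lambda)$.

The value of $\|\hat z\|$ distinguishes the cases. ∎

### 4.3 Proof of Theorem 4.1(b)

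We run $O(N)$ binary searches simultaneously. Each call to Lemma 4.5 will advance at least one of them.

In a block, write $\sigma^*_{ij}=\sigma_{ij}(z^*)$. This matrix is nonnegative and Monge. Unless the block is a single edge, normalization ensures that every column contains a tight edge, so Lemma 4.4 applies.

For adjacent columns define the form $\delta_{ij}=\sigma_{i,j+1}-\sigma_{ij}$. Its linear part does not depend on $i$. By the Monge property, its value is nonincreasing in $i$.

**State.** In each block we maintain two kinds of intervals, all initially full.

- For each row $i$, an interval $J_i$ of columns contains every $j$ with $\sigma^*_{ij}=0$.
- For each pair of adjacent columns $j,j+1$, there is an interval $I_j$ of rows. We know that $\delta_{ij}(z^*)>0$ for rows before $I_j$, and that $\delta_{ij}(z^*)<0$ for rows after it.

When $I_j$ becomes empty, we know the nonzero sign of $\delta_{ij}(z^*)$ for every row $i$. If it is positive, delete all columns after $j$ from $J_i$. If it is negative, delete all columns up to and including $j$. By Lemma 4.4, the deleted entries are not tight. Thus we also maintain the invariant
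$$j,\ j+1\in J_i\quad\Longrightarrow\quad I_j\ne\emptyset. \tag{3}$$

**Probes.** For each nonempty $J_i$, take the form $\sigma_{ij}$ at its middle column $j$. For each nonempty $I_j$, take $\delta_{ij}$ at its middle row $i$. Call these $O(N)$ forms the *probes*.

The probes are spanning. Indeed, a tight edge in row $i$ lies in $J_i$. By (3), the linear part of its slack is that of the probe for $J_i$, plus or minus the linear parts of the probes for the intervening column pairs. We already know that the tight slacks are spanning.

**One iteration.** Choose a basis $B$ among the probes and compute its common zero $z$. Apply Lemma 4.5 with $\varepsilon=1/(8\kappa\Lambda)$. If $z=z^*$, stop.

Otherwise let $\theta=\max_{\varphi\in B}|\varphi(z^*)|$. Lemma 4.3 gives $0<\|z-z^*\|\le\kappa\theta$. So every form has values at $\hat z$ and $z^*$ that differ by at most $\theta/8$. Choose $\varphi\in B$ maximizing $|\varphi(\hat z)|$. Then $|\varphi(z^*)|\ge3\theta/4$, and $\varphi(z^*)$ has the same sign as $\varphi(\hat z)$.

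If $\varphi=\delta_{ij}$, this sign halves $I_j$.

If $\varphi=\sigma_{ij}$, the edge $(i,j)$ is not tight. For a single-edge block, empty $J_i$. For any other block, find the row $i'$ minimizing $\sigma_{i'j}(\hat z)$. Column $j$ contains a tight edge, so $\sigma^*_{i'j}\le\theta/4<\sigma^*_{ij}$. If $i'>i$, then for every $j'\ge j$ the Monge property gives
$$\sigma^*_{ij'}\ \ge\ \sigma^*_{ij'}-\sigma^*_{i'j'}\ \ge\ \sigma^*_{ij}-\sigma^*_{i'j}\ >\ 0.$$
If $i'<i$, the same holds for every $j'\le j$. Deleting these columns halves $J_i$.

**Cost.** Every iteration but the last halves one of $O(N)$ intervals. So there are $O(N\log N)$ iterations, each using $N\operatorname{poly}(d,\log(NL))$ operations.

Each iteration recomputes $z$ from the input costs, and only index intervals pass between iterations. Within an iteration, the weights, scales and potentials are affine combinations of the input costs with rational coefficients of polynomial bit length. On rational input, all numbers therefore have polynomial bit length. ∎

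## 5. Flows on surfaces

From now on, $d=2g+1$.

### 5.1 The dual linear program

This formulation is from [CEN12]. A flow is an antisymmetric function on darts, conserved except at $s$ and $t$. Missing reverse arcs have capacity zero. Let $C_\Sigma$ be the sum of all capacities.

Make $G$ cubic by adding zero-capacity loops and splitting vertices with edges of capacity $C_\Sigma$ in both directions. This preserves the genus and the maximum flow value, and the size stays $O(n)$. The dual graph $H$ is then a triangulation, possibly with loops and parallel edges. Each dart of $H$ has as its cost $c$ the capacity of the corresponding primal dart. Call the faces dual to $s$ and $t$ *special*.

Partition the edges into a spanning tree of $G$, a spanning tree of $H$, and $2g$ leftover edges [Epp03]. Let $f_1$ be the unit flow on the $s$–$t$ path in the primal tree. Let $f_2,\dots,f_d$ be the unit circulations on the fundamental cycles of the leftover edges. Set $h(e)=(f_1(e),\dots,f_d(e))$. By flow conservation, $h$ sums to zero around every nonspecial face of $H$.

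Every flow can be written as
$$f(e)=h(e)\cdot x+\pi(v)-\pi(u)\qquad\text{for each dart }e=uv\text{ of }H. \tag{4}$$
Here the dual tree determines $\pi$ up to a constant, and the leftover edges then determine $x_2,\dots,x_d$. What remains is a flow on the primal tree, hence equal to $x_1f_1$. Conversely, (4) always defines a flow of value $x_1$. It respects the capacities exactly when $\pi$ is feasible for $w_x=c-h\cdot x$.

Let $P$ be the set of $x$ for which $H$ has no negative cycle. The construction shows that $0\in P\subseteq[-2C_\Sigma,2C_\Sigma]^d$. It suffices to find the lexicographic maximum $x^*$ of $P$ and a feasible potential for it. Equation (4) then gives a maximum flow, and a search in the residual graph gives a minimum cut.

For integer capacities $x^*$ is integral, because the flow polytope is integral and integral flows have integral $x$.

### 5.2 Cutting into disks and annuli

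**Lemma 5.1.** Let $2\le\ell\le\sqrt n$ be an integer. In $d^{O(1)}n$ time we can refine $H$, preserving $P$ and keeping size $O(n)$, and find a subgraph $Y$ of size $O(d^2n/\ell)$ with the following properties.

1. Cutting along $Y$ and discarding the special faces leaves *pieces* that are disks or annuli. Every edge lies in $Y$ or in a piece.
2. The labels sum to zero around each face inside a piece.
3. Each annulus has size $O(\ell^2)$.
4. The annuli fall into $O(d^2)$ classes. All annuli in a class have the same *period*, meaning the sum of the labels around a suitably oriented boundary cycle.

*Proof.* Take a breadth-first tree of $H$. Mark $2g$ further edges that, together with the tree, cut the surface into a disk. Also mark the edges of the special faces. Let $X$ consist of the marked edges and the tree paths from their endpoints to the root. It arises from the tree and the marked edges by pruning leaves, so all its faces are disks.

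Call the root, the endpoints of marked edges, and the branch vertices of $X$ *corners*. They divide $X$ into $O(d)$ *arcs*. Each arc is a single edge or a path of strictly monotone depth. The faces of $X$ are therefore polygons with $O(d)$ sides in total.

Extend depth linearly over the triangles. Its half-integer level sets are disjoint simple closed curves, and together they cross each edge at most once. Keep only the curves that meet $X$. Inside the polygons they form disjoint chords, which divide the polygons into *cells*. Each chord joins two distinct sides, because an arc meets each level set at most once.

Call a cell a *rectangle* if it has exactly two chords and no corner. In each polygon, adjacency across chords makes the cells into a tree. Every cell with at most one chord contains a corner. So these trees have $O(d)$ leaves and $O(d)$ branch nodes in total. All but $O(d)$ cells are therefore rectangles.

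The boundary of a cell alternates between chords and segments of $X$. On each segment the depth stays in $[j-\frac12,j+\frac12]$ for some integer $j$. Consecutive segments lie on the same side of their common chord, so they have the same $j$. Call this $j$ the *level* of the cell. A level is *critical* if it has a cell that is not a rectangle. There are $O(d)$ critical levels. Every cell in a special face contains a corner, so its level is critical.

Both segments of a rectangle at level $j$ run monotonically from $j-\frac12$ to $j+\frac12$. At a noncritical level, the rectangles thus glue cyclically along their segments into annuli, each with one lower and one upper boundary curve. Over a maximal run of noncritical levels, these annuli stack into longer annuli, which we call *tubes*.

Each run has $O(d)$ tubes, since every tube meets an arc at the run's first level. So there are $O(d^2)$ tubes in total.

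Choose a residue modulo $\ell$ such that the level sets $j+\frac12$, for $j$ in that residue class, cross $O(n/\ell)$ edges. Add the kept curves of these level sets to $H$ as follows.

- Subdivide each crossed edge, placing its costs and label on one half and zeros on the other.
- Each curve segment cuts off a corner of a triangle. Give each of its darts the cost and label of the two-edge path around that corner.

The new darts are shortcuts of existing walks, so $P$ is unchanged. The labels still sum to zero around all faces outside the special ones.

The chosen level sets group the cells into *slabs* of at most $\ell$ consecutive levels. Call a slab *bad* if it contains a critical level or more than $\ell^2$ faces. There are $O(d+n/\ell^2)$ bad slabs, and each contains $O(d\ell)$ edges of $X$.

Let $Y$ consist of the chosen curves and the parts of $X$ in bad slabs. Its size is $O(n/\ell+d^2\ell+dn/\ell)=O(d^2n/\ell)$. The pieces in bad slabs are polygons cut along chords, so they are disks. The other pieces are portions of tubes, so they are annuli, each of size $O(\ell^2)$. Annuli in the same tube have the same period, because the labels sum to zero around every face between them. ∎

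Call the vertices of $Y$ *terminals*. Every boundary vertex of a piece is a copy of a terminal, and there are $O(d^2n/\ell)$ such copies in total.

### 5.3 Compressing disks

A *flat disk* is a connected plane graph with nonnegative costs, terminals on one face, and labels of the form $h(uv)=\psi(v)-\psi(u)$. Every disk piece is flat, by Lemma 5.1(2).

**Lemma 5.2.** Consider a flat disk with $m=O(n)$ edges and $\tau$ terminals. It can be replaced by a parametric block graph that, for every $x$, has no negative cycle and has the same distances between terminals. We can achieve either

- (a) size $O(\tau\log n)$, in time $O(d(m+\tau^2)\log n)$; or
- (b) size $O((m/\sqrt\ell+\tau\sqrt\ell)\log\ell)$, in time $O(d(m+\tau\sqrt\ell)\log\ell)$.

*Proof.* The label of a path depends only on its endpoints. So it suffices to preserve distances under $c$ and give each new edge $uv$ the label $\psi(v)-\psi(u)$. Part (a) is then (F4b).

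For (b), subdivide edges to make the graph simple, and apply (F4a) with $r=\ell$. If $m<\ell$, use a single region. Keep as single edges all regions with more than $\sqrt\ell$ unshared terminals. Their total size is $O(\tau\sqrt\ell)$. In every other region, the terminals and shared vertices number $O(\sqrt\ell)$ and lie on $O(1)$ faces. Apply (F4b) to its components. ∎

### 5.4 Unrolling annuli

Let $A$ be an annulus with $m$ edges and period $a$. Let $\omega$ be the suitably oriented signed indicator of a dual path between its two holes. Then $h-\omega a$ sums to zero around every face, including the holes. Hence
$$h(uv)=\omega(uv)\,a+\psi(v)-\psi(u)$$
for some $\psi$. Up to a potential, the weights on $A$ are therefore $c-\lambda\omega$, where $\lambda=a\cdot x$.

Choose a vertex $p_0$ on one boundary and $p_1$ on the other, and apply (F5) to both. This gives an interval $[\lambda^-,\lambda^+]$ and $O(m)$ *breakpoints of $A$*. Compute feasible potentials at $\lambda^-$ and $\lambda^+$ by (F4c). Linear interpolation then gives a feasible potential anywhere in the interval. Over all annuli, this preprocessing takes $O(dn\log^2\ell)$ time.

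**Lemma 5.3.** Let $I\subseteq[\lambda^-,\lambda^+]$ be a closed interval with no breakpoint of $A$ in its interior. In $O(dm\log m)$ time we can build two flat disks of size $O(m)$ that map into $A$, preserving costs and labels. Their terminals are $O(1)$ copies of each boundary vertex of $A$. For every $\lambda\in I$ and all boundary vertices $u,v$, some shortest $u$–$v$ walk in $A$ lifts to one of the disks.

*Proof.* Compute a simple shortest $p_0$–$p_1$ path at the midpoint of $I$. Its weight and the $p_0$–$p_1$ distance are both affine on $I$. The first is at least the second, with equality at the midpoint. So the path is shortest throughout $I$.

Take a subpath $\Gamma$ from the first boundary to the second that has no other boundary vertex. In the universal cover of $A$, the lifts of $\Gamma$ bound consecutive closed disks $F_i$, $i\in\mathbb Z$. Our first disk is $F_{-1}\cup F_0\cup F_1$, with the lifted boundary vertices as terminals. It is flat by Lemma 5.1(2).

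Fix $\lambda\in I$. Let $u$ be on the first boundary, and let $S$ be a simple shortest $u$–$v$ path. If $S$ avoids $\Gamma$, it lifts to $F_0$. Otherwise, let $y$ be its first vertex on $\Gamma$, and let $y'$ be its last vertex on the suffix of $\Gamma$ starting at $y$. Then
$$S[u,y]\;\Gamma[y,y']\;S[y',v]$$
is also a shortest walk.

Let $Q$ be $S[u,y]$ followed by that whole suffix of $\Gamma$. It is a simple path between the two boundaries, and it has pairwise disjoint lifts $Q_i\subseteq F_i$. Lift the displayed walk so that it follows $Q_0$ up to $y'$. After $y'$ the walk avoids $Q$, so its lift avoids $Q_{-1}$ and $Q_1$. But a path crossing $F_i$ from one lift of $\Gamma$ to the other must meet $Q_i$. Hence the lift stays in our disk.

The second disk is built in the same way from a shortest $p_1$–$p_0$ path. It handles vertices $u$ on the second boundary. ∎

### 5.5 Finding the right intervals

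Let $k=O(d^2)$ be a positive upper bound on the number of classes. For class $j$, let $a_j$ be its period. Its *range* is the intersection of the intervals $[\lambda^-,\lambda^+]$ of its annuli.

Cut the range at every $\lceil n/\ell^3\rceil$-th breakpoint of the class, in sorted order. This gives $O(\min(n,\ell^3))$ closed *intervals*, each with fewer than $n/\ell^3$ breakpoints in its interior. They have positive length, unless the range is a single point. Repeated median selection finds them for all classes in $O(n\log\ell)$ time.

The *model* of an annulus $A$ for an interval $I$ is the pair of disks from Lemma 5.3, if that lemma applies. Otherwise it is a copy of $A$.

Consider the following finite linear system in $x$ and a potential $\pi$ on the terminals:
$$
\begin{aligned}
&a_j\cdot x\text{ lies in the range of class }j&&\text{for every }j,\\
&\pi(v)-\pi(u)\le w_x(S)&&\text{for every admissible }u\text{–}v\text{ path }S.
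\end{aligned}\tag{5}
$$
A path is *admissible* if it is a dart of $Y$, or a simple path inside a piece between two boundary vertices.

Every $x\in P$ extends to a solution of (5). Conversely, a solution of (5) leaves no negative cycle inside any piece. We can extend its potential into each piece by
$$\pi(v)=\min_u\big(\pi(u)+\operatorname{dist}(u,v)\big), \tag{6}$$
where $u$ ranges over the boundary vertices and distances are taken in the piece. By (5), this does not change the boundary values. It therefore gives a feasible potential on $H$.

Computing (6) takes $O(dn\log\ell)$ time in total. In disks, use (F4c) with the costs $c$ and a source placed in the outer face. In annuli, use Dijkstra's algorithm with the interpolated potential.

**The algorithm.** Give every interval mass $1$, and repeat the following round.

1. In each class, select at most $4k$ intervals so that every run of unselected intervals has at most a $1/(4k)$ fraction of the class's mass. A greedy left-to-right scan does this.
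2. Glue the following along the terminals: $Y$, all disk pieces, and the models of each annulus for all selected intervals of its class. Add loops expressing the range constraints and $\|x\|\le2C_\Sigma$.
3. Compress all flat disks by Lemma 5.2, and keep everything else as single edges. Apply Theorem 4.1 to obtain $(x,\pi)$.
4. If $a_j\cdot x$ lies in a selected interval for every $j$, stop. Otherwise, for each class where this fails, call the maximal unselected run containing $a_j\cdot x$ its *gap*. Double the mass of every interval in every gap.

Apart from the added loops, the graph in step 2 maps into $H$, preserving costs and labels. Its polyhedron therefore contains $P$, and the loops make it bounded. So Theorem 4.1 applies, and $x$ is lexicographically at least $x^*$.

**Lemma 5.4.** The algorithm stops after $O(k\log\ell)$ rounds. When it stops, $x=x^*$ and $(x,\pi)$ satisfies (5).

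*Proof.* In every round, $(x,\pi)$ satisfies the range constraints and the constraints from $Y$ and the disk pieces. If class $j$ has no gap, its selected models contain shortest paths at $a_j\cdot x$. So the constraints from that class hold too. At termination, therefore, (5) holds. This gives $x\in P$ and hence $x=x^*$.

We claim that in every other round, the gap of some class $j$ contains $a_j\cdot x^*$. Suppose not, and fix a solution $(x^*,\pi^*)$ of (5). We show that $(x,\pi)$ satisfies every constraint that is tight at $(x^*,\pi^*)$.

Only a constraint for a $u$–$v$ path $S$ in an annulus of a class $j$ with a gap needs checking. Put $\lambda^*=a_j\cdot x^*$ and $\lambda=a_j\cdot x$. Tightness implies that $S$ is shortest at $\lambda^*$.

Let $\mu$ be the endpoint of the gap nearer to $\lambda^*$. It belongs to a selected interval, differs from $\lambda^*$, and lies between $\lambda^*$ and $\lambda$. Some $u$–$v$ walk $S'$ that is shortest at $\mu$ lifts to a selected model. The weight of $S'$ minus the weight of $S$ is affine in the parameter. It is nonnegative at $\lambda^*$ and nonpositive at $\mu$, so it is nonpositive at $\lambda$. Thus
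$$\pi(v)-\pi(u)\le w_x(S')\le w_x(S),$$
as required.

A sufficiently small step from $(x^*,\pi^*)$ towards $(x,\pi)$ therefore preserves (5). Lexicographic maximality forces $x=x^*$. But then the gap of each class $j$ that has one contains $a_j\cdot x^*$, a contradiction. This proves the claim.

At most two intervals of class $j$ contain $a_j\cdot x^*$, so there are at most $2k$ such intervals overall. After $T$ nonfinal rounds, one of them has mass at least $2^{T/(2k)}$. The mass of each class grows by a factor of at most $1+1/(4k)$ per round. Hence
$$2^{T/(2k)}\le O(\ell^3)\,e^{T/(4k)}.$$
Since $(\ln2)/2>1/4$, this gives $T=O(k\log\ell)$. ∎

### 5.6 Running times

In one round, the flat disks have $O(kn)$ edges and $O(kd^2n/\ell)$ terminals in total. Each selected interval leaves fewer than $n/\ell^3$ annuli uncompressed, so these annuli have total size $O(k^2n/\ell)$. All labels have norm $O(n)$.

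*Proof of Theorem 1.* Take $\ell=\lfloor\sqrt n\rfloor$ and use Lemma 5.2(a). The block graph has size $N=d^{O(1)}\sqrt n\log n$ and is built in $d^{O(1)}n\log n$ time. By Theorem 4.1(b), a round takes $d^{O(1)}n\log^{O(1)}n$ operations. There are $O(d^2\log n)$ rounds. Equations (6) and (4) then give the flow. Only the interval masses pass between rounds, so bit lengths stay polynomial. ∎

*Proof of Theorem 2.* Use Lemma 5.2(b). The block graph has size $N=d^{O(1)}n\log\ell/\sqrt\ell$ and is built in $d^{O(1)}n\log\ell$ time. Its costs are integers of magnitude $(nC)^{O(1)}$. So Theorem 4.1(a) takes $Nd^{O(1)}\log^{c_0}(nC)$ time, for an absolute constant $c_0\ge1$.

Take $\ell=\lceil\log^{2c_0}(nC)\rceil$. With $\varepsilon_0=1/(5c_0)$, we have $\ell\le\sqrt n$ for all sufficiently large $n$. Each of the $O(d^2\log\ell)$ rounds takes $d^{O(1)}n\log\ell$ time. Including preprocessing and flow recovery, the total is
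$$d^{O(1)}n\log^2\ell=d^{O(1)}n(\log\log(nC))^2.\qquad∎$$

## 6. Two consequences

**Nonorientable surfaces.** Both theorems extend to nonorientable surfaces. Lift the network to the orientable double cover. Join the two copies of $s$, and likewise the two copies of $t$, by edges of large capacity on new handles. A flow in $G$ lifts to a flow of twice its value. Conversely, averaging a flow over the two lifts of each edge gives a flow in $G$ of half its value.

**Negative weights in planar graphs.** Consider a planar digraph with integer weights of magnitude at most $n^{O(1)}$. In $O(n(\log\log n)^2)$ time we can detect a negative cycle or compute single-source distances. This improves the $O(n\log n)$ bound of [Kar24].

To prove this, add the missing reverse darts with large weights, and apply (F4a) with $r$ a sufficiently large power of $\log n$. Apply (F4c) in each region, and then (F4b) to the reduced weights. Undoing the reweighting gives a block graph of size $N=O(n\log r/\sqrt r)$, in $O(n\log^2r)$ time.

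Normalize this graph as in Section 4 and apply Theorem 3.2 with $\eta=1/(3N)$. This takes $O(n)$ time. If a potential is returned, integrality rules out negative cycles. One clipped search then gives the distances from the root within $1/3$, and rounding makes them exact. Extend them into the regions by (6), and finish with the linear-time algorithm in (F4c).
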